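\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\en}{\mathfrak e}
\newcommand{\ds}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title[On the parabolic sinh-Gordon model in the plane]{On the parabolic sinh-Gordon model in the plane: global existence and uniqueness of the invariant measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

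\begin{document}

\begin{abstract}
We study the stochastic quantization equation of the massless sinh-Gordon model on $\R^2$. For every $\beta^2<8\pi$, we prove global well-posedness, an a priori bound independent of the initial and boundary data, and exponential synchronization of any two solutions driven by the same noise. The dynamics therefore has a unique invariant measure, which we identify as the limit of the Gibbs measures with zero boundary conditions. This confirms two predictions of Abdelghani, Bauerschmidt, Bodineau and Dagallier. The range is sharp: for $\beta^2\geq 8\pi$, the same approximations converge to the linear heat equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}

The subject of this article is the parabolic sinh-Gordon model in the whole plane,
\begin{equation}\label{eq}
\left\{
\begin{aligned}
&\partial_t\varphi-\Delta\varphi=-2\lambda\,\wick{\sinh(\beta\varphi)}+\sqrt2\,\xi,\qquad t>0,\quad x\in\R^2,\\
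&\varphi_0=u.
\end{aligned}
\right.
\end{equation}
Here $\beta,\lambda>0$, $\xi$ is a space-time white noise, and the colons indicate a multiplicative renormalization. Equation \eqref{eq} is the Langevin dynamics of the formal action $\int\frac12|\nabla\varphi|^2+\frac{2\lambda}{\beta}\wick{\cosh(\beta\varphi)}$. It contains no mass term.

The equation is singular, since its linear part produces a logarithmically correlated distribution. The exponentials of such a field are Gaussian multiplicative chaos measures \cite{Kah,RV}. They are non-degenerate exactly when $\beta^2<8\pi$, and they have a second moment only when $\beta^2<4\pi$.

The sinh-Gordon model is a basic example of an integrable quantum field theory whose mass is generated by the interaction. Rigorous results cover the cylinder \cite{GGV}, the free energy \cite{BOW} and a hierarchical version \cite{ABHZ}. Recently, Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} proved a uniform logarithmic Sobolev inequality for $\beta^2<4\pi$, and constructed a massive measure on the plane in that range. At the end of \cite[Section 2.1]{ABBD}, they predict that \eqref{eq} has a unique invariant measure, and that this measure is the infinite-volume limit with zero boundary conditions. Our purpose is to prove both statements for all $\beta^2<8\pi$.

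This first requires a solution theory. The equation with a \emph{single} exponential was studied on compact surfaces by Garban \cite{Gar} and by Oh, Robert and Wang \cite{ORW}. Their fixed-point arguments, insofar as they also apply to the hyperbolic sine, are confined to $\beta^2<8\pi(3-2\sqrt2)\approx1.37\pi$. Hoshino, Kawabi and Kusuoka \cite{HKK} reached $\beta^2<8\pi$ on the torus, using that the remainder has a sign when there is only one exponential. This property is lost in \eqref{eq}, and we know of no pathwise theory for the hyperbolic sine in the full range, even on the torus. Elliptic versions with a mass term are treated in \cite{BDV,GHR}, and the wave equation on the torus in \cite{FZ}.

As for ergodicity in infinite volume, it is known for $\Phi^4_2$ above the critical temperature \cite{BDW}, and for $\Phi^4_3$ at small coupling \cite{DHYZ}; see also \cite{DG} for a fractional model.

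\medskip

Our starting point is the uniqueness argument of Deya, Fukuizumi and Thomann \cite[Section 6]{DFT} for $\Phi^4_3$ with a harmonic potential, which itself follows \cite{DHYZ}. The difference of two solutions solves a linear equation. One restarts the stochastic objects at a time $s$, and a ``coming down from infinity'' bound \cite{MW,MoW} controls the coefficients of this equation by the noise after time $s$ alone. Independence from the past then gives a contraction. In \cite{DFT}, the non-negative part of the potential is discarded, and the decay comes from the spectral gap of the harmonic oscillator. Here the linear part has no gap, and the non-negative potential is the only source of decay. The following steps are needed to exploit it.

\smallskip\noindent
$(i)$ We solve the equation in the energy space, with measure coefficients, using monotonicity in place of a fixed point. This is in the spirit of the $L^1$ theory of elliptic equations with measures \cite{BMP}. As in \cite{HKK}, we use moments of the chaos of order slightly larger than one.

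\smallskip\noindent
$(ii)$ The two chaoses are mutually singular, so the nonlinearity is not coercive pointwise. We replace pointwise coercivity by a Poincar\'e inequality relative to the chaos (Lemma \ref{lem:poinc}), and deduce that solutions come down from infinity.

\smallskip\noindent
$(iii)$ We run the energy identity backwards in time. On an event which is independent of the past, the size of the difference at time $s$ is then bounded by the energy dissipated during $[s,s+1]$. Widman's hole-filling argument \cite{Wid} turns this into exponential decay. No small parameter and no correlation inequality is involved.

\medskip

To state the result, set
\[
\kappa:=\frac{\beta^2}{4\pi},\qquad \omega(x):=(1+|x|^2)^{-3/2},\qquad L^q_\omega:=L^q(\R^2,\omega\,dx).
\]
Our space of initial conditions is $\cE:=\cE_0+L^2_\omega$, where
\begin{equation}\label{E0}
\cE_0:=\Big\{Y\in\mathcal S'(\R^2):\ \int_0^1\!\!\int t^{\kappa/2}\cosh\big(\beta e^{t\Delta}Y\big)\,\omega\,dx\,dt<\infty\Big\}.
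\end{equation}
It carries the $\sigma$-field induced by $\mathcal S'$. We call a bounded measurable function $F$ on $\cE$ Lipschitz if $|F(u)-F(u')|\leq\|F\|_{\rm Lip}\|u-u'\|_{L^2_\omega}$ whenever $u-u'\in L^2_\omega$. The regularized equation is
\begin{equation}\label{eq-eps}
\partial_t\varphi^\eps-\Delta\varphi^\eps=-2\lambda\eps^{\kappa}\sinh(\beta\varphi^\eps)+\sqrt2\,e^{\eps^2\Delta}\xi,\qquad \varphi^\eps_0=e^{\eps^2\Delta}u .
\end{equation}
The notion of solution is given in Definition \ref{def:sol}.

\begin{theorem}\label{thm:main}
Let $0<\beta^2<8\pi$ and $\lambda>0$. There are constants $c,C>0$ such that the following holds.

\smallskip\noindent
$(i)$ For every $u\in\cE$, equation \eqref{eq} almost surely has a unique global solution $\varphi^u$. For all $T>0$, the solutions of \eqref{eq-eps} converge to $\varphi^u$ in probability in $\mathcal C([0,T];\mathcal D'(\R^2))$.

\smallskip\noindent
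$(ii)$ The solutions form a Markov process in $\cE$, with semigroup $(P_t)$. If $u-u'\in L^2_\omega$, then $\|\varphi^u_t-\varphi^{u'}_t\|_{L^2_\omega}\leq e^{Ct}\|u-u'\|_{L^2_\omega}$.

\smallskip\noindent
$(iii)$ There is exactly one solution $\varphi^*$ on $\R\times\R^2$. It is stationary, and every solution $\varphi$ on $(0,\infty)\times\R^2$ satisfies
\begin{equation}\label{sync}
\E\big[\|\varphi_t-\varphi^*_t\|^2_{L^2_\omega}\big]\leq Ce^{-ct},\qquad t\geq1 .
\end{equation}
The law $\mu$ of $\varphi^*_0$ is the unique invariant probability measure of $(P_t)$. For every Lipschitz $F$ and $t\geq 1$,
\[
\sup_{u\in\cE}|P_tF(u)-\mu(F)|\leq C\|F\|_{\rm Lip}\,e^{-ct}.
\]

\smallskip\noindent
$(iv)$ Let $\mu_R$ be the sinh-Gordon measure on $(-R,R)^2$ with zero boundary conditions, defined in \eqref{muR}. For every $\psi\in\mathcal C^\infty_c(\R^2)$ and every large integer $R$,
\[
\big|\mu_R\big(e^{i\langle\cdot,\psi\rangle}\big)-\mu\big(e^{i\langle\cdot,\psi\rangle}\big)\big|\leq C_\psi e^{-cR}.
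\]
\end{theorem}

\begin{remark}
In \eqref{sync}, nothing is assumed about $\varphi$ as $t\to0$ or $|x|\to\infty$. Hence every stationary solution has marginal $\mu$, and the choice of $\cE$ plays no role in the uniqueness statement.
\end{remark}

\begin{remark}
The parameter $b$ of \cite{ABBD} is given by $b^2=\beta^2/8\pi$. Up to the normalization of the field and of $\lambda$, the measures $\mu_R$ are the zero boundary measures considered there. So for $b^2<\frac12$, $\mu$ is the measure of \cite[Section 2.1]{ABBD}.
\end{remark}

The restriction on $\beta$ cannot be removed. Let $\Psi_{0,\cdot}$ denote the solution of $(\partial_t-\Delta)\Psi=\sqrt2\xi$ started from zero.

\begin{theorem}[Triviality]\label{thm:triv}
Let $\beta^2\geq8\pi$ and $u=0$. For every $T>0$,
\[
\lim_{\eps\to0}\ \sup_{t\leq T}\ \E\big[\|\varphi^\eps_t-e^{\eps^2\Delta}\Psi_{0,t}\|_{L^1_\omega}\big]=0 .
\]
\end{theorem}

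\begin{remark}
Theorem \ref{thm:triv} concerns the normalization \eqref{eq-eps}. We do not address whether a larger prefactor gives a nonlinear limit at $\beta^2=8\pi$.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec2} defines solutions and recalls the facts on multiplicative chaos that we use. Section \ref{sec3} proves well-posedness and the Markov property, and Section \ref{sec4} the a priori bound. Synchronization and uniqueness of the invariant measure are established in Section \ref{sec5}, and the measure is identified in Section \ref{sec6}. Theorem \ref{thm:triv} is proved in Section \ref{sec7}. The appendices contain the deterministic lemmas and the Poincar\'e inequality for the chaos.

\section{Setting and outline}\label{sec2}

We write $Q_r:=(-r,r)^2$. Unless indicated otherwise, constants depend only on $\beta$ and $\lambda$. Until Section \ref{sec7} we assume $\kappa<2$, and we fix $p\in(1,2]$ and $\theta\in(0,1)$ with
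\begin{equation}\label{ptheta}
\theta p<(p-1)(2-\kappa p).
\end{equation}

\subsection{Equations with measure coefficients}

A dyadic square is a set $S=2^{-k}(j+[0,1)^2)$ with $k\geq0$ and $j\in\mathbb Z^2$. Its side is $\ell_S$, and $f_S$ is the mean of $f$ over $S$. For a measure $m$, set
\[
A_S(m):=\sup\big\{(\ell_S/\ell_{S'})^{\theta}\,m(S'):\ S'\subset S\text{ dyadic}\big\}.
\]
Let $I$ be an open interval and $U\subset\R^2$ an open set. A pair $N=(N^+_t,N^-_t)_{t\in I}$ of measurable families of measures on $U$ is \emph{regular} if $t\mapsto A_S(N^\pm_t)$ is in $L^p_\loc(I)$ for every dyadic $S$ with $\overline S\subset U$. We identify $N^\pm$ with the space-time measure $N^\pm_t\,dt$.

Functions in $H^1_\loc$ are always evaluated at their Lebesgue points. By Lemma \ref{lem:trace}, they are then defined $N^\pm_t$-almost everywhere, for almost every $t$. Consider the equation
\begin{equation}\label{det}
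\partial_tv=\Delta v-\cN(v),\qquad \cN(v):=e^{\beta v}N^+-e^{-\beta v}N^- .
\end{equation}

\begin{definition}\label{def:det}
Let $N$ be regular. A function $v\in L^2_\loc(I;H^1_\loc(U))$ is a \emph{local solution} of \eqref{det} if the measures $e^{\pm\beta v}N^\pm$ are locally finite and \eqref{det} holds in distributions.

A local solution on $(0,\infty)\times\R^2$ is a \emph{global solution} with initial value $u\in\mathcal S'$ if $\int_0^T\!\int\omega\,e^{\pm\beta v}dN^\pm<\infty$ for all $T$, and
\begin{equation}\label{duh}
v_t=e^{t\Delta}u-\int_0^te^{(t-r)\Delta}\cN(v)_r\,dr,\qquad t>0.
\end{equation}
\end{definition}

For local solutions $v,v'$ and $D=v-v'$, define the non-negative measures
\[
\en(v):=|\nabla v|^2+v_+e^{\beta v}N^++v_-e^{-\beta v}N^-,\qquad
\ds:=|\nabla D|^2+D\big(\cN(v)-\cN(v')\big),
\]
which we call the energy and the dissipation. For every $K>0$,
\begin{gather}
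|\nabla v|^2+v\,\cN(v)\geq\en(v)-\beta^{-1}(N^++N^-),\label{ineq1}\\
e^{\pm\beta v}N^\pm\leq e^{\beta K}N^\pm+K^{-1}\en(v),\label{ineq2}\\
\ds\geq|\nabla D|^2+\beta D^2e^{-\beta(|v|+|v'|)}N^+.\label{ineq3}
\end{gather}
The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{lem:chain}
Let $N$ be regular. Let $f\in L^2_\loc(I;H^1_\loc(U))$ solve $\partial_tf=\Delta f-\nu$, where $\nu$ is a locally finite signed measure with $\nu\ll N^++N^-$. Then $f\in\mathcal C(I;L^1_\loc(U))$. For $\Theta\in\mathcal C^2(\R)$ with $\Theta',\Theta''$ bounded,
\begin{equation}\label{chain}
(\partial_t-\Delta)\Theta(f)=-\Theta''(f)|\nabla f|^2-\Theta'(f)\nu .
\end{equation}
Suppose also that the negative part of $f\nu$ is locally finite. Then $f\nu$ is locally finite, and for all $t_1<t_2$ in $I$ and all smooth $\eta$ with compact spatial support in $U$,
\begin{equation}\label{energy}
\frac12\Big[\int\eta^2f^2\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\eta^2\big(|\nabla f|^2+f\nu\big)=\int_{t_1}^{t_2}\!\!\int\big(\eta\,\partial_t\eta\,f^2-2\eta f\,\nabla\eta\cdot\nabla f\big).
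\end{equation}
\end{lemma}

In particular, \eqref{energy} applies to $f=v$ and to $f=D$.

\subsection{Probability framework}

The noise $\xi$ is defined on $\R\times\R^2$. We fix any filtration $(\cF_t)$ to which $\xi$ is adapted, and such that the noise after time $t$ is independent of $\cF_t$. We use two standard results on multiplicative chaos.

\smallskip\noindent
\textbf{(G1)} \cite{Ber}, \cite[Theorem 3]{Sha}. Let $X$ be a centred Gaussian field on $U$ with covariance $-\frac1{2\pi}\log|x-y|+g(x,y)$, where $g$ is continuous. There are random measures $\wick{e^{\pm\beta X}}$, with mean the Lebesgue measure, such that
\[
\int_B\exp\big(\pm\beta X_\eps-\tfrac{\beta^2}2\E[X_\eps^2]\big)\,dx\longrightarrow\wick{e^{\pm\beta X}}(B)\qquad\text{in }L^1(\PP)
\]
for every relatively compact Borel set $B$. Here $X_\eps$ is the convolution of $X$ with a smooth compactly supported mollifier. For the stationary fields $\Psi_{s,t}$ below, one may also take $X_\eps=e^{\eps^2\Delta}X$.

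\smallskip\noindent
\textbf{(G2)} \cite[Section 2]{RV}. Let $X$ be a centred Gaussian field on $(0,1)^2$, either continuous or as in (G1), with covariance at most $-\frac1{2\pi}\log|x-y|+C_0$. Let $m=\wick{e^{\beta X}}$ be its exponential, normalized to have mean the Lebesgue measure. Then for dyadic $S\subset[0,1)^2$ and $q>0$,
\[
\E[m(S)^p]\leq C\ell_S^{(2+\kappa)p-\kappa p^2},\qquad \E\big[m([0,1)^2)^{-q}\big]\leq C_q,
\]
with constants depending on $X$ only through $C_0$. These are the moment bounds for the scale invariant field, transferred by Kahane's convexity inequality.

\smallskip
Since $(2+\kappa)p-\kappa p^2-2=(p-1)(2-\kappa p)$, summing over $S$ and using \eqref{ptheta} gives, in the setting of (G2),
\begin{equation}\label{frost}
\E\big[A_{[0,1)^2}(m)^p\big]\leq\sum_S\ell_S^{-\theta p}\,\E[m(S)^p]\leq C .
\end{equation}
These measures almost surely give no mass to dyadic lines, so we need not distinguish open from half-open squares when integrating against them.

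For $X$ as in (G1), and with $\gamma$ the Euler constant, set
\[
M^\pm(X):=\lambda\,(e^{\gamma}/8)^{\kappa/2}\,e^{\beta^2g(x,x)/2}\,\wick{e^{\pm\beta X}} .
\]
For a fixed compactly supported mollifier, $M^\pm(X)$ is the limit of $\eps^\kappa e^{\pm\beta X_\eps}$ times a constant that does not depend on $X$. So if $X,X'$ are two such fields and $X'-X$ is almost surely continuous, then
\begin{equation}\label{shift}
M^\pm(X')=e^{\pm\beta(X'-X)}M^\pm(X).
\end{equation}

The linear solution started at time $s$ is $\Psi_{s,t}:=\sqrt2\int_s^te^{(t-r)\Delta}\xi(dr)$. With $p_\sigma$ the heat kernel,
\begin{equation}\label{cov}
\E\big[e^{a\Delta}\Psi_{0,t}(x)\,e^{a'\Delta}\Psi_{0,t'}(x')\big]=\int_{|t-t'|+a+a'}^{t+t'+a+a'}p_\sigma(x-x')\,d\sigma .
\end{equation}
For $\Psi_{s,t}$ one finds $g(x,x)=\frac1{4\pi}\log(8e^{-\gamma}(t-s))$. Writing $\Psi^\eps_t:=e^{\eps^2\Delta}\Psi_{0,t}$, we therefore have
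\begin{equation}\label{Ms}
\begin{aligned}
M^\pm_{s,t}&:=M^\pm(\Psi_{s,t})=\lambda(t-s)^{\kappa/2}\wick{e^{\pm\beta\Psi_{s,t}}},\\
m^{\eps,\pm}_t&:=\lambda\eps^\kappa e^{\pm\beta\Psi^\eps_t}=\lambda(t+\eps^2)^{\kappa/2}\wick{e^{\pm\beta\Psi^\eps_t}} .
\end{aligned}
\end{equation}
We take versions that are measurable in $t$. By \eqref{frost}, $M_{s,\cdot}$ is almost surely regular on $(s,\infty)\times\R^2$.

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{eq} on $I\times U$ is an adapted process $(\varphi_t)_{t\in I}$, continuous in $\mathcal D'(U)$, with the following property. For every $s\in I$, almost surely, $\varphi-\Psi_{s,\cdot}$ is a local solution of \eqref{det} on $(I\cap(s,\infty))\times U$ with $N=M_{s,\cdot}$.

A \emph{global solution} with initial value $u$ is a process $\varphi=\Psi_{0,\cdot}+v$, where $v$ is a global solution of \eqref{det} with $N=M_{0,\cdot}$ and initial value $u$. Equation \eqref{eq-eps} is understood in the same way, with $\Psi^\eps$, $m^\eps$ and $e^{\eps^2\Delta}u$.
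\end{definition}

For $s<s'<t$, the field $\Psi_{s,t}-\Psi_{s',t}=e^{(t-s')\Delta}\Psi_{s,s'}$ is smooth and solves the heat equation. By \eqref{shift}, the property required at time $s$ implies the same property at time $s'$, with the same measure $\cN$. In particular, the dissipation $\ds$ of two solutions does not depend on $s$.

\section{Well-posedness for rough initial conditions}\label{sec3}

\subsection{The deterministic problem}

We use repeatedly that $|\nabla\omega|+|\Delta\omega|\leq C\omega$, and that $e^{t\Delta}\omega\leq C_T\,\omega$ for $t\leq T$. A regular $N$ on $(0,\infty)\times\R^2$ is called \emph{tempered} if
\[
|N|_T:=\int_0^T\!\!\int\omega\,d(N^++N^-)<\infty\qquad\text{for all }T.
\]
For tempered coefficients, we write $N^n\to N$ if the following holds for all dyadic $S$ and all $0<\tau<T$:
\begin{itemize}
\item[(a)] the quantities $\int_\tau^TA_S(N^{n,\pm}_t)^p\,dt$ and $|N^n|_T$ are bounded in $n$;
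\item[(b)] $\int_0^T|N^{n,\pm}_t(S)-N^\pm_t(S)|\,dt\to0$.
\end{itemize}

\begin{proposition}\label{prop:det}
$(i)$ Let $v,v'$ be global solutions for the same regular $N$, with initial values $u,u'$ such that $u-u'\in L^2_\omega$. Then $\|v_t-v'_t\|_{L^2_\omega}\leq e^{Ct}\|u-u'\|_{L^2_\omega}$.

\smallskip\noindent
$(ii)$ If $N$ is tempered and $f\in L^2_\omega$, there is a global solution $w$ with initial value $f$, and
\begin{equation}\label{global-en}
\sup_{t\leq T}\|w_t\|^2_{L^2_\omega}+\int_0^T\!\!\int\omega\,\en(w)\leq C_T\big(\|f\|^2_{L^2_\omega}+|N|_T\big).
\end{equation}

\smallskip\noindent
$(iii)$ If $N^n\to N$ and $f^n\to f$ in $L^2_\omega$, the corresponding solutions converge in $\mathcal C([0,T];\mathcal D')$. If the coefficients are random, with (a) and (b) holding in probability, the solutions converge in probability.
\end{proposition}

\begin{proof}
\emph{Step 1: contraction.} Let $D=v-v'$. By \eqref{duh}, $D\in\mathcal C([0,\infty);L^1_\omega)$ and $D_0=u-u'$. Set
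\begin{equation}\label{Theta}
\Theta_n(d):=n^2\log\cosh(d/n).
\end{equation}
This function is convex and Lipschitz, and $\Theta'_n(D)(\cN(v)-\cN(v'))\geq0$. So \eqref{chain} gives $(\partial_t-\Delta)\Theta_n(D)\leq0$. Test against $\omega\chi(\cdot/R)$, with $\chi$ a cut-off function, and let $R\to\infty$. Gronwall's lemma yields
\[
\int\omega\,\Theta_n(D_t)\leq e^{Ct}\int\omega\,\Theta_n(D_0).
\]
Since $\Theta_n(d)$ increases to $d^2/2$, this proves $(i)$.

\smallskip
\emph{Step 2: compactness.} Let $N^n\to N$ and $f^n\to f$, and let $w^n$ be global solutions satisfying \eqref{global-en}. Fix a bounded set $B$. By (b), the functions $t\mapsto N^{n,\pm}_t(B)$ are bounded by a uniformly integrable family on $(0,T)$. By \eqref{ineq2} and \eqref{global-en}, the functions $t\mapsto|\cN^n(w^n)_t|(B)$ are then uniformly integrable.

It follows that $t\mapsto\langle w^n_t,\psi\rangle$ is equicontinuous on $[0,T]$ for each test function $\psi$. Moreover $\partial_tw^n$ is bounded in $L^1(0,T;H^{-2}_\loc)$, and $w^n$ is bounded in $L^2(0,T;H^1_\loc)$. By the Aubin--Lions lemma \cite[Corollary 4]{Sim}, a subsequence converges in $L^2_\loc$ and in $\mathcal C([0,T];\mathcal D')$ to some $w$ with $w_0=f$.

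By Lemma \ref{lem:limit}, $w$ is a local solution for $N$, and the left-hand side of \eqref{global-en} is lower semicontinuous along the subsequence. By \eqref{ineq2}, $\int_0^T\!\int\omega\,e^{\pm\beta w}dN^\pm<\infty$. Uniqueness for the linear heat equation among tempered distributions then gives \eqref{duh}. By Step 1, the whole sequence converges.

\smallskip
\emph{Step 3: existence.} Define $N^{n,\pm}_t$ in three operations. Spread the mass of $N^\pm_t$ uniformly over each dyadic square of side $2^{-n}$. Restrict the result to $Q_n$. Finally, truncate its density at a level so high that at most $1/n$ of mass is lost on $(0,n)\times Q_n$. Then $A_S(N^{n,\pm}_t)\leq A_S(N^\pm_t)$ when $\ell_S\geq2^{-n}$, and $|N^n|_T\leq C|N|_T$. Hence $N^n\to N$.

Take bounded, compactly supported $f^n\to f$. Picard iteration gives a bounded local-in-time solution $w^n$. It is global, because the maximum principle gives $|w^n_t|\leq\|f^n\|_\infty+t\max_\pm\|N^{n,\pm}\|_\infty$. Testing the equation against $\omega w^n$ and using \eqref{ineq1} gives \eqref{global-en}. Step 2 now proves $(ii)$, and then the first part of $(iii)$.

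\smallskip
\emph{Step 4: random coefficients.} Given $\delta>0$, choose countably many deterministic bounds in (a) which hold on events $\Omega_n$ of probability at least $1-\delta$. Every subsequence has a further subsequence along which (b) holds almost surely. Along it, Step 2 shows that $\mathbf 1_{\Omega_n}(w^n-w)\to0$ almost surely. This gives convergence in probability.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} $(i)$}

Uniqueness follows from Proposition \ref{prop:det} $(i)$. Write $u=Y+f$ with $Y\in\cE_0$ and $f\in L^2_\omega$. By Jensen's inequality,
\[
\cosh(\beta e^{t\Delta}Y)\leq e^{(t-s)\Delta}\cosh(\beta e^{s\Delta}Y),\qquad s<t.
\]
So the integral in \eqref{E0} is finite over every interval $(0,T)$, and $e^{t\Delta}Y\in L^2_\omega$ for all $t>0$. Set
\[
N^\pm_t:=e^{\pm\beta e^{t\Delta}Y}M^\pm_{0,t},\qquad N^{\eps,\pm}_t:=e^{\pm\beta e^{(t+\eps^2)\Delta}Y}m^{\eps,\pm}_t .
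\]
By \eqref{Ms}, $\E|N|_T$ and $\E|N^\eps|_T$ are bounded uniformly in $\eps\leq 1$. Let $w$ and $w^\eps$ be the global solutions for $(N,f)$ and $(N^\eps,e^{\eps^2\Delta}f)$. Then
\begin{equation}\label{decomp}
\varphi^u_t:=\Psi_{0,t}+e^{t\Delta}Y+w_t,\qquad \varphi^\eps_t:=\Psi^\eps_t+e^{(t+\eps^2)\Delta}Y+w^\eps_t
\end{equation}
solve \eqref{eq} and \eqref{eq-eps}. By construction they are adapted.

Condition (a) holds in probability for $N^\eps$, by \eqref{frost}. For each $t>0$, (G1) gives $N^{\eps,\pm}_t(S)\to N^\pm_t(S)$ in $L^1(\PP)$. The function $t\mapsto\E N^{\eps,\pm}_t(S)$ is the translate by $\eps^2$ of the integrable function $t\mapsto\E N^\pm_t(S)$, so it converges in $L^1(0,T)$. By the generalized dominated convergence theorem, (b) holds in $L^1(\PP)$. Proposition \ref{prop:det} $(iii)$ concludes the proof. \qed

\subsection{Markov property}

By \eqref{cov}, $\E\cosh(\beta e^{r\Delta}\Psi_{0,t}(x))=((t+r)/r)^{\kappa/2}$. Hence $\Psi_{0,t}\in\cE_0$ almost surely, and \eqref{decomp} shows that $\varphi^u_t\in\cE$.

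The solution of \eqref{eq-eps} is a Lipschitz function of $e^{\eps^2\Delta}u\in L^2_\omega$. So its limit in probability $\varphi^u_t$ has a version which is jointly measurable in $u$ and the noise. By \eqref{shift} and \eqref{duh}, the process $(\varphi^u_t)_{t\geq s}$ is the global solution started at time $s$ from $\varphi^u_s$, with coefficients $M_{s,\cdot}$. These coefficients and $\Psi_{s,\cdot}$ are independent of $\cF_s$, and their law does not depend on $s$ up to a time shift. Uniqueness therefore gives
\[
\E\big[F(\varphi^u_{s+t})\,\big|\,\cF_s\big]=P_tF(\varphi^u_s),\qquad P_tF(u):=\E[F(\varphi^u_t)] .
\]
Together with Proposition \ref{prop:det} $(i)$, this proves Theorem \ref{thm:main} $(ii)$.

\section{A priori bounds}\label{sec4}

\subsection{Main result}

We now show that solutions come down from infinity, in time and in space. The variable $Z_t$ below is the one in Lemma \ref{lem:poinc}.

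\begin{theorem}\label{thm:cdi}
There is a random variable $\cY$, depending only on the noise during the time interval $(0,1]$ and with $\E\cY<\infty$, such that the following holds almost surely. Every local solution $v$ of \eqref{det} on $I\times Q_3$, with $I\supset(0,1]$ and $N=M_{0,\cdot}$, satisfies
\[
\int_{1/2}^1\big(Z_t+\|v_t\|^2_{H^1(Q_1)}\big)\,dt\leq\cY .
\]
\end{theorem}

By translation invariance, the same statement holds around every point of space-time.

\subsection{Proof of Theorem \ref{thm:cdi}}

Set
\[
\cY_0:=\int_{1/4}^1\big(Z_t+M^+_{0,t}(Q_2)+M^-_{0,t}(Q_2)\big)\,dt .
\]
Then $\cY_0\geq1$ and $\E\cY_0<\infty$. For $k\geq0$, define
\[
r_k:=2-2^{-k},\quad \Gamma_k:=\big(\tfrac14+2^{-k-2},1\big)\times Q_{r_k},\quad n_k:=\int_{\Gamma_k}v^2,\quad e_k:=\int_{\Gamma_k}\en(v).
\]
The sequence $(n_k)$ is bounded, since all $\Gamma_k$ lie in a compact subset of $I\times Q_3$. We use an iteration over nested domains, as in \cite{Gia}.

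\smallskip
\emph{Step 1: local energy estimate.} Take $\eta=1$ on $\Gamma_k$, vanishing near the bottom and the sides of $\Gamma_{k+1}$, with $|\partial_t\eta|+|\nabla\eta|\leq C2^k$. By \eqref{energy}, \eqref{ineq1} and Young's inequality,
\begin{equation}\label{cacc}
e_k\leq C_14^kn_{k+1}+C\cY_0 .
\end{equation}

\smallskip
\emph{Step 2: coercivity.} Let $\delta\in(0,2^{-k}]$, and fix $t$. Let $K$ be the exponent in Lemma \ref{lem:poinc}. Choose $L=C\log(Z_t/\delta)$, with $C$ so large that $\beta^{-1}e^{-\beta L}(Z_t/\delta)^K\leq\delta$. This is possible because $Z_t/\delta\geq2$. We have
\[
(\pm v-L)_+^2\leq\beta^{-1}e^{-\beta L}\,v_\pm e^{\pm\beta v}.
\]
Apply Lemma \ref{lem:poinc} on $Q_{r_k}$ to the function $(v-L)_+$ with $M^+_{0,t}$, and to $(-v-L)_+$ with $M^-_{0,t}$. Adding the results gives
\[
\int_{Q_{r_k}}(|v_t|-L)_+^2\leq\delta\int_{Q_{r_k}}\en(v)_t .
\]
Now use $v^2\leq2(|v|-L)_+^2+2L^2$ and $\log^2Z_t\leq CZ_t$, and integrate in time:
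\begin{equation}\label{coer}
n_k\leq2\delta e_k+C\big(\cY_0+\log^2\delta\big).
\end{equation}

\smallskip
\emph{Step 3: iteration.} We may assume $C_1\geq1$. Take $\delta=4^{-k-1}/C_1$. Then \eqref{cacc} and \eqref{coer} give
\[
n_k\leq\tfrac12n_{k+1}+C(1+k^2)\cY_0 .
\]
As $(n_k)$ is bounded, iterating yields $n_0\leq n_1\leq C\cY_0$. Then $e_0\leq C\cY_0$ by \eqref{cacc}. The theorem follows with $\cY=C\cY_0$. \qed

\section{Existence and uniqueness of the invariant measure}\label{sec5}

The central estimate of the paper is local in space and time. Write $\mathcal C_\ell:=(-\ell,\ell)\times Q_\ell$.

\begin{theorem}\label{thm:sync}
There are $c,C>0$ such that for all $\ell\geq5$, any two solutions $\varphi,\varphi'$ of \eqref{eq} on $\mathcal C_\ell$ satisfy
\[
\E\Big[\sup_{|t|\leq1}\|\varphi_t-\varphi'_t\|^2_{L^2(Q_1)}\Big]\leq Ce^{-c\ell}.
\]
The same bound holds for every translate of $\mathcal C_\ell$.
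\end{theorem}

We first explain how it implies the ergodic statement.

\begin{proof}[Proof of Theorem \ref{thm:main} $(iii)$]
Let $\varphi,\varphi'$ be solutions on $(s,\infty)\times\R^2$. Apply Theorem \ref{thm:sync} around the points $(t,a)$, $a\in\mathbb Z^2$, with $\ell=t-s$, and sum against the integrable weight $\omega$. This gives
\begin{equation}\label{sync2}
\E\|\varphi_t-\varphi'_t\|^2_{L^2_\omega}\leq Ce^{-c(t-s)}
\end{equation}
for $t-s\geq5$. For $1\leq t-s\leq5$, the same bound follows from Theorem \ref{thm:cdi} and \eqref{energy}.

Let $\varphi^{(s)}$ be the global solution started from $0$ at time $s$. By \eqref{sync2}, $\varphi^{(s)}_t-\varphi^{(t-1)}_t$ converges in $L^2(\PP;L^2_\omega)$ as $s\to-\infty$. So $\varphi^{(s)}_t$ has a limit $\varphi^*_t\in\cE$, which is adapted and stationary in $t$. By the Lipschitz bound in Theorem \ref{thm:main} $(ii)$, for every $r$, the process $(\varphi^*_t)_{t\geq r}$ is a version of the global solution started from $\varphi^*_r$. Hence $\varphi^*$ is a solution on $\R\times\R^2$, and its marginal $\mu$ is invariant.

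Estimate \eqref{sync} is a case of \eqref{sync2}. Letting $s\to-\infty$ in \eqref{sync2} shows that $\varphi^*$ is the only solution on $\R\times\R^2$. Applying \eqref{sync} to $\varphi^u$ gives the bound on $P_tF-\mu(F)$. Finally, if $\mu'$ is invariant, then $\mu'(F)=\mu'(P_tF)\to\mu(F)$ for $F=e^{i\langle\cdot,\psi\rangle}$ and $\psi\in\mathcal C_c^\infty$. Thus $\mu'=\mu$.
\end{proof}

\subsection{Dynamics of the difference}

The next proposition takes the place of the spectral gap of the linear part.

\begin{proposition}\label{prop:obs}
Let $\varphi,\varphi'$ be solutions on $I\times Q_3$ with $[0,1]\subset I$, and let $D=\varphi-\varphi'$. Then
\[
\E\int_{Q_{1/2}}D_0^2\leq C\,\E\int_0^1\ds_t(Q_1)\,dt .
\]
\end{proposition}

\begin{proof}
Fix $\eta\in\mathcal C_c^\infty(Q_1)$ equal to $1$ on $Q_{1/2}$. Set
\[
a(t):=\int\eta^2D_t^2,\qquad \mathcal J:=\int_0^1\ds_t(Q_1)\,dt .
\]
Norms in this proof are taken over $Q_1$.

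\smallskip
\emph{Step 1: backward estimate.} By the Poincar\'e inequality, $\|D_t\|^2_{L^2}\leq C(a(t)+\|\nabla D_t\|_{L^2}^2)$. Since \eqref{energy} is an equality, it gives for $0\leq r\leq t\leq1$
\[
a(r)\leq a(t)+C\mathcal J+C\int_r^ta(r')\,dr' .
\]
Gronwall's lemma, applied backwards in time, yields
\begin{equation}\label{back}
a(0)\leq C\big(a(t)+\mathcal J\big),\qquad t\in[0,1].
\end{equation}

\smallskip
\emph{Step 2: good times.} Let $v=\varphi-\Psi_{0,\cdot}$, $v'=\varphi'-\Psi_{0,\cdot}$ and $h=|v|+|v'|$. Set $K_0:=2\E\cY$ and $\Omega_0:=\{\cY\leq K_0\}$, so that $\PP(\Omega_0)\geq\frac12$. On $\Omega_0$, Theorem \ref{thm:cdi} and Markov's inequality provide a set $G\subset(\frac12,1)$ of measure at least $\frac14$ on which
\[
Z_t\leq8K_0,\qquad \|h_t\|_{H^1}\leq4\sqrt{K_0}.
\]
We claim that for $t\in G$ and all $f\in H^1_\loc(Q_3)$,
\begin{equation}\label{goodtime}
\|f\|^2_{L^2}\leq C\Big(\|\nabla f\|^2_{L^2}+\int_{Q_1}f^2e^{-\beta h_t}\,dM^+_{0,t}\Big).
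\end{equation}
By homogeneity and the Poincar\'e inequality, it suffices to bound the right-hand side from below when $f$ has mean $1$ and $\|f-1\|_{L^2}+\|\nabla f\|_{L^2}\leq\frac14$. Set
\[
H:=16\sqrt{K_0},\qquad F:=\big(1-|f-1|-h_t/H\big)_+ .
\]
As $|Q_1|=4$, we have $\|F\|_{L^2}\geq1$. Also $\|\nabla F\|_{L^2}\leq\frac12$. Lemma \ref{lem:poinc} with $\delta=1$ therefore gives
\[
\int_{Q_1}F^2\,dM^+_{0,t}\geq\tfrac34(8K_0)^{-K}.
\]
Where $F>0$, we have $F\leq f$ and $h_t<H$. So $F^2\leq e^{\beta H}f^2e^{-\beta h_t}$, which proves \eqref{goodtime}.

\smallskip
\emph{Step 3: independence.} By \eqref{goodtime} and \eqref{ineq3}, $a(t)\leq C\ds_t(Q_1)$ for almost every $t\in G$. Averaging \eqref{back} over $G$ gives
\[
a(0)\,\mathbf 1_{\Omega_0}\leq C\mathcal J .
\]
Now $a(0)$ is $\cF_0$-measurable, while $\Omega_0$ is independent of $\cF_0$. Hence $\frac12\E[a(0)]\leq\E[a(0)\mathbf 1_{\Omega_0}]\leq C\,\E\mathcal J$.
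\end{proof}

\subsection{Conclusion: proof of Theorem \ref{thm:sync}}

Let $D=\varphi-\varphi'$, and set $U_k:=\E\int_{\mathcal C_k}D^2$ for integers $k\leq\ell-3$. Cover $\mathcal C_k$ by translates of $(\frac12,1)\times Q_1$. On each of them, $D$ is the difference of two functions to which Theorem \ref{thm:cdi} applies. Therefore
\begin{equation}\label{Uk}
U_k\leq Ck^3 .
\end{equation}

Now let $k\leq\ell-5$. Tile $Q_k$ by translates of $Q_{1/2}$, and apply Proposition \ref{prop:obs} on each tile and at each time $t\in(-k,k)$. Summing and integrating gives
\[
U_k\leq C\,\E\big[\ds(\mathcal C_{k+1})\big].
\]
Next apply \eqref{energy} to $D$ on the time interval $(-k-2,k+1)$, with $\eta=1$ on $\mathcal C_{k+1}$ and $\eta$ supported in $\mathcal C_{k+2}$. The derivatives of $\eta$ vanish on $\mathcal C_{k+1}$, so Young's inequality gives
\[
\E\big[\ds(\mathcal C_{k+1})\big]\leq C(U_{k+2}-U_{k+1}).
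\]
Thus $U_k\leq C_2(U_{k+2}-U_k)$, that is,
\[
U_k\leq\frac{C_2}{1+C_2}\,U_{k+2}.
\]
Iterating and using \eqref{Uk}, we obtain $U_2\leq Ce^{-c\ell}$. A last application of \eqref{energy} gives
\[
\sup_{|t|\leq1}\|D_t\|^2_{L^2(Q_1)}\leq C\int_{\mathcal C_2}D^2,
\]
and the theorem follows. \qed

\section{Identification of the invariant measure}\label{sec6}

Let $R$ be a positive integer, and let $\Delta_R$ be the Dirichlet Laplacian on $Q_R$. The process
\[
X_t:=\sqrt2\int_{-\infty}^te^{(t-r)\Delta_R}\xi(dr)
\]
is stationary. Its marginal $\mu^0_R$ is the free field on $Q_R$ with zero boundary conditions. Its covariance is as in (G1), with $g$ bounded above. Hence $M^\pm(X_t)$ has mean $q(x)\,dx$, with $q$ bounded, and \eqref{frost} holds up to the boundary. Define
\begin{equation}\label{muR}
\mu_R(dX):=\frac{e^{-V(X)}\mu^0_R(dX)}{\mu_R^0(e^{-V})},\qquad V(X):=\frac1\beta\big(M^+(X)+M^-(X)\big)(Q_R).
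\end{equation}
Let $\widetilde\PP$ be the probability measure with density proportional to $e^{-V(X_0)}$ with respect to $\PP$.

\begin{proposition}\label{prop:dir}
There is a solution $\varphi^R$ of \eqref{eq} on $(0,\infty)\times Q_R$ such that, under $\widetilde\PP$, $\varphi^R_t$ has law $\mu_R$ for every $t>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} $(iv)$]
The density of $\widetilde\PP$ is $\cF_0$-measurable. So under $\widetilde\PP$ the noise after time $0$ is still white, with increments independent of the past. Let $\psi$ be supported in $Q_k$, and let $\varphi^0$ be the global solution started from $0$.

Apply Theorem \ref{thm:sync} under $\widetilde\PP$ to $\varphi^R$ and $\varphi^0$, around the points $(R,a)$ with $a\in Q_k$, and with $\ell=R-k$. This gives
\[
\widetilde\E\,\big|\langle\varphi^R_R-\varphi^0_R,\psi\rangle\big|\leq C_\psi e^{-cR}.
\]
The process $\varphi^0$ has the same law under $\PP$ and $\widetilde\PP$, so \eqref{sync} completes the proof.
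\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dir}]
\emph{Step 1: Galerkin approximation.} Let $\Pi_n$ be the projection onto the first $n$ eigenfunctions of $\Delta_R$, which are products of sines. By (G1),
\[
N^{n,\pm}_t:=q\,\exp\big(\pm\beta\Pi_nX_t-\tfrac{\beta^2}2\E[(\Pi_nX_t)^2]\big)=\E\big[M^\pm(X_t)\,\big|\,\Pi_nX_t\big].
\]
Set $V_n(X_t):=\beta^{-1}(N^{n,+}_t+N^{n,-}_t)(Q_R)$. Let $w^n$, with values in the range of $\Pi_n$, solve
\[
\partial_tw^n=\Delta w^n-\Pi_n\cN^n(w^n),\qquad w^n_0=0 .
\]
Testing against $w^n$ and using \eqref{ineq1} gives
\begin{equation}\label{gal}
\frac12\|w^n_t\|^2_{L^2(Q_R)}+\int_0^t\!\!\int_{Q_R}\en(w^n)\leq\int_0^tV_n(X_r)\,dr .
\end{equation}
In particular $w^n$ is global.

The process $\Pi_nX+w^n$ solves the finite-dimensional Langevin equation with smooth, strictly convex potential $\frac12\|\nabla\cdot\|^2_{L^2}+V_n$. The remaining modes of $X$ form an independent stationary process. So for $F=e^{i\langle\cdot,\psi\rangle}$ and $\psi\in\mathcal C_c^\infty(Q_R)$,
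\begin{equation}\label{galinv}
\E\big[F(X_t+w^n_t)\,e^{-V_n(X_0)}\big]=\E\big[F(X_0)\,e^{-V_n(X_0)}\big].
\end{equation}

\smallskip
\emph{Step 2: convergence.} Extend $w^n$ to $\R^2$ by successive odd reflections in the sides of $Q_R$. Extend $N^{n,\pm}$ and $N^\pm_t:=M^\pm(X_t)$ by the same reflections, exchanging the signs $\pm$ each time. The extended $w^n$ solves the same equation on the torus of side $4R$, where $\Pi_n$ is now a Fourier projection.

By Jensen's inequality, $\E A_S(N^{n,\pm}_t)^p\leq\E A_S(N^\pm_t)^p\leq C_R$. By martingale convergence, $N^{n,\pm}_t(S)\to N^\pm_t(S)$ in $L^1(\PP)$. Thus conditions (a) and (b) hold in probability. By periodicity, \eqref{gal} gives a bound of the form \eqref{global-en}.

We can now repeat Steps 2 and 4 of the proof of Proposition \ref{prop:det}. The only change is the projection $\Pi_n$. It is a contraction in $H^{-2}$, so the bound on $\partial_tw^n$ is unaffected. In the weak formulation, it replaces a smooth odd periodic test function $\psi$ by $\Pi_n\psi$, which converges to $\psi$ uniformly. This error vanishes in the limit, because $\cN^n(w^n)$ has bounded mass by \eqref{ineq2} and \eqref{gal}. Hence $w^n$ converges in probability to the global solution $w$ for $(N,0)$.

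\smallskip
\emph{Step 3: conclusion.} Set $\varphi^R:=X+w$ on $Q_R$. For $s>0$, the field $X-\Psi_{s,\cdot}$ solves the homogeneous heat equation on $(s,\infty)\times Q_R$, so it is smooth there. By \eqref{shift}, $\varphi^R$ is a solution of \eqref{eq} on $(0,\infty)\times Q_R$. Since $V_n(X_0)\to V(X_0)$ in $L^1(\PP)$, we can pass to the limit in \eqref{galinv}. This identifies the law of $\varphi^R_t$ under $\widetilde\PP$.
\end{proof}

\section{Triviality beyond the threshold}\label{sec7}

We prove Theorem \ref{thm:triv}, so now $\kappa\geq2$. The coefficients $m^\eps$ are continuous functions. They are therefore regular for any $p\in(1,2]$ and $\theta\in(0,1)$, and Proposition \ref{prop:det} applies to them. We may assume that $T$ is an integer.

\smallskip
\emph{Step 1: reduction to one exponential.} Write $m=m^{\eps,+}$ and $w=\varphi^\eps-\Psi^\eps$. Let $y\geq0$ be the global solution of
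\[
\partial_ty=\Delta y+e^{-\beta y}m,\qquad y_0=0 .
\]
The source term in the equation for $-w-y$ is non-positive on the set $\{-w>y\}$. Repeat Step 1 of the proof of Proposition \ref{prop:det} with a convex $\Theta$ that vanishes exactly on $(-\infty,0]$. This gives $-w\leq y$. By the symmetry $\xi\mapsto-\xi$, it is enough to show that $\sup_{t\leq T}\E\|y_t\|_{L^1_\omega}\to0$.

The law of $(y,m)$ is invariant under spatial translations. So by \eqref{duh}, for $t\leq T$,
\[
\E\|y_t\|_{L^1_\omega}\leq C\,\E\int_0^T\!\!\int_{[0,1)^2}e^{-\beta y}m .
\]
Recall that $\E m_t=\lambda(t+\eps^2)^{\kappa/2}$. Times smaller than $\delta=4^{-k_0}$ therefore contribute at most $C\delta$. By H\"older's inequality, it remains to prove that for fixed $\delta$,
\begin{equation}\label{sigma}
\E[\sigma(B)]\to0,\qquad \sigma:=e^{-(1+\beta)y}m,\qquad B:=[\delta,T)\times[0,1)^2 .
\end{equation}
Constants may now depend on $\delta$ and $T$.

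\smallskip
\emph{Step 2: a deterministic bound.} For dyadic $r$ with $r^2\leq\delta/2$, tile $B$ by cells $\mathsf c=[ir^2,(i+1)r^2)\times S$ with $\ell_S=r$. By \eqref{chain},
\[
(\partial_t-\Delta)(1-e^{-y})\geq\sigma .
\]
Test against a cut-off function equal to $1$ on $\mathsf c$ and supported at parabolic distance of order $r$ from it. Since $0\leq1-e^{-y}\leq1$, we get
\begin{equation}\label{cell}
\sigma(\mathsf c)\leq Cr^2 .
\end{equation}

\smallskip
\emph{Step 3: thick cells.} Let $(t_{\mathsf c},x_{\mathsf c})$ be a corner of $\mathsf c$. Set
\[
L:=\log(1/r),\qquad Y_{\mathsf c}:=\beta\,e^{r^2\Delta}\Psi_{0,t_{\mathsf c}}(x_{\mathsf c}),
\]
and call $\mathsf c$ thick if $Y_{\mathsf c}\geq2\kappa L$. By \eqref{cov}, $Y_{\mathsf c}$ has variance $2\kappa L+O(1)$. So $\mathsf c$ is thick with probability at most $CL^{-1/2}r^{\kappa}$. There are at most $Tr^{-4}$ cells. By \eqref{cell}, the thick cells of side $r$ carry an expected $\sigma$-mass of at most
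\[
Cr^{\kappa-2}L^{-1/2}\leq CL^{-1/2}.
\]

Fix an integer $J$. For $1\leq j\leq J$, use the scales
\[
r_j:=2^{-\lfloor(\log_2(1/\eps))^{j/J}\rfloor}\geq\eps,\qquad L_j:=\log(1/r_j).
\]
The expected $\sigma$-mass of all thick cells at these $J$ scales tends to $0$ as $\eps\to0$.

For $(t,x)\in B$, let $Y_j$ be the variable attached to the cell of side $r_j$ that contains $(t,x)$. By \eqref{cov}, uniformly on $B$,
\[
\operatorname{Cov}(Y_i,Y_j)=2\kappa\min(L_i,L_j)+O(1),\qquad \operatorname{Cov}\big(Y_j,\beta\Psi^\eps_t(x)\big)=2\kappa L_j+O(1).
\]
Weighting $\PP$ by $m_t(x)/\E m_t(x)$ shifts $Y_j$ by the second covariance. Also $L_i/L_j\to0$ for $i<j$. So under the weighted measure, the variables $(Y_j-2\kappa L_j)/\sqrt{2\kappa L_j}$ converge in law to $J$ independent standard Gaussians, uniformly on $B$. The weighted probability that $(t,x)$ lies in no thick cell therefore tends to $2^{-J}$.

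Since $\sigma\leq m$, we conclude that $\limsup_{\eps\to0}\E[\sigma(B)]\leq C2^{-J}$, with $C$ independent of $J$. Letting $J\to\infty$ proves \eqref{sigma}. \qed

\appendix

\section{Some functional inequalities}\label{appA}

\begin{lemma}\label{lem:trace}
Let $S$ be dyadic, let $m$ be a measure with $A_S(m)<\infty$, and let $f$ be of class $H^1$ in a neighbourhood of $\overline S$. Then $m$-almost every point of $S$ is a Lebesgue point of $f$.

For $2^{-k}\leq\ell_S$, let $\mathsf E_kf$ be the function equal to $f_{S'}$ on each dyadic $S'\subset S$ of side $2^{-k}$. Then
\begin{equation}\label{trace}
\int_S|f-\mathsf E_kf|^2\,dm\leq C\,(2^{-k}/\ell_S)^{\theta}A_S(m)\int_S|\nabla f|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $m(S\cap B(x,r))\lesssim r^\theta$, Fubini's theorem gives $\int_S\|\nabla f\|^2_{L^2(B(x,r))}\,m(dx)\lesssim r^\theta$ for small $r$. Hence, for $m$-almost every $x\in S$, the series $\sum_j\|\nabla f\|_{L^2(B(x,2^{-j}))}$ over large $j$ converges. In dimension two, the mean oscillation of $f$ on a ball is at most $C$ times the $L^2$ norm of $\nabla f$ on that ball. So every such $x$ is a Lebesgue point, and $\mathsf E_jf(x)\to f(x)$.

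Similarly, $|\mathsf E_{j+1}f-\mathsf E_jf|^2\leq C\int_{S'}|\nabla f|^2$ on each dyadic $S'$ of side $2^{-j}$. Therefore
\[
\|\mathsf E_{j+1}f-\mathsf E_jf\|^2_{L^2(S,m)}\leq C(2^{-j}/\ell_S)^\theta A_S(m)\int_S|\nabla f|^2 .
\]
Summing the square roots over $j\geq k$ gives \eqref{trace}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:chain}]
We have $\nu=\nu_t\,dt$, where the local mass of $\nu_t$ is locally integrable in $t$. Locally, $f$ is the sum of a smooth function and a Duhamel integral of $\nu$. Such an integral is continuous in $L^1$, so $f\in\mathcal C(I;L^1_\loc)$.

Let $f^\delta=\rho_\delta*f$ be a mollification in space only, with $\rho$ even and supported in the unit ball. Then $f^\delta$ is smooth in $x$ and absolutely continuous in $t$. It satisfies \eqref{chain} with $\rho_\delta*\nu$ in place of $\nu$. Tested against $\psi$, the last term equals
\[
\iint\rho_\delta*\big(\psi\,\Theta'(f^\delta)\big)\,d\nu .
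\]
At a Lebesgue point $x$ of $f_t$, we have $\sup_{|x'-x|\leq\delta}|f^\delta_t(x')-f_t(x)|\to0$. By Lemma \ref{lem:trace}, the integrand thus converges boundedly to $\psi\Theta'(f)$, $\nu$-almost everywhere. The other terms converge because $f^\delta\to f$ in $L^2_\loc(I;H^1_\loc)$. This proves \eqref{chain}.

Now test \eqref{chain} against $\eta^2$ between $t_1$ and $t_2$, with $\Theta=\Theta_n$ as in \eqref{Theta}. We have
\[
\Theta_n(d)\uparrow d^2/2,\qquad 0\leq\Theta'_n(d)/d\uparrow1,\qquad 0\leq\Theta''_n\uparrow1 .
\]
If $f_{t_1}\in L^2_\loc$, monotone and dominated convergence give \eqref{energy}, with all terms finite. This is the case for almost every $t_1$. The identity then shows that $f_t\in L^2_\loc$ at all later times, so it holds for every $t_1$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $N^n\to N$. Let $v^n\to v$ in $L^2_\loc((0,\infty)\times\R^2)$, and suppose that the energies $\en^n(v^n)$, formed with $N^n$, are locally bounded. Then
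\[
\iint\psi\,\en(v)\leq\liminf_n\iint\psi\,\en^n(v^n)
\]
for all test functions $\psi\geq0$, and $e^{\pm\beta v^n}N^{n,\pm}\to e^{\pm\beta v}N^\pm$ in distributions.
\end{lemma}

\begin{proof}
Let $\Theta$ be bounded and Lipschitz, and let $\psi$ be a test function. Set $f^n=\psi\Theta(v^n)$ and $f=\psi\Theta(v)$. These functions are bounded in $L^\infty\cap L^2_tH^1_x$, and $f^n\to f$ in $L^2$. Fix a unit dyadic square $S$. By \eqref{trace} and the Cauchy--Schwarz inequality,
\[
\int_S|f^n_t-\mathsf E_kf^n_t|\,dN^{n,\pm}_t\leq CA_S(N^{n,\pm}_t)\min\big(1,2^{-k\theta/2}\|\nabla f^n_t\|_{L^2}\big).
\]
The conjugate exponent $p'$ of $p$ is at least $2$. So by H\"older's inequality and (a), the time integral of the right-hand side is at most $C2^{-k\theta/p'}$, uniformly in $n$. The same bound holds for $f$ and $N$.

For fixed $k$, condition (b) and bounded convergence in measure give
\[
\iint_S\mathsf E_kf^n\,dN^{n,\pm}\to\iint_S\mathsf E_kf\,dN^\pm .
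\]
Letting $k\to\infty$ and summing over $S$, we obtain
\[
\iint\psi\,\Theta(v^n)\,dN^{n,\pm}\to\iint\psi\,\Theta(v)\,dN^\pm .
\]

Take $\Theta(d)=\min(d_\pm e^{\pm\beta d},K)$ and let $K\to\infty$. Together with the weak lower semicontinuity of the gradient term, this gives the energy inequality. Then take $\Theta(d)=e^{\beta\min(\pm d,K)}$. The error made by this truncation is at most $K^{-1}$ times the energy, uniformly in $n$. This gives the convergence.
\end{proof}

\section{About the chaos}\label{appB}

\begin{lemma}\label{lem:poinc}
There are a constant $K\geq1$ and random variables $Z_t\geq2$, $t\in[\frac14,1]$, such that $Z_t$ depends only on $\Psi_{0,t}$, $\sup_t\E Z_t<\infty$, and the following holds almost surely. Let $\delta\in(0,1]$, and let $\Lambda\subset[-2,2)^2$ be a union of dyadic squares of side at least $\delta$. Then for all $f\in H^1_\loc(Q_3)$ and both signs,
\[
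\int_\Lambda f^2\leq\delta\int_\Lambda|\nabla f|^2+(Z_t/\delta)^K\int_\Lambda f^2\,dM^\pm_{0,t}.
\]
\end{lemma}

\begin{proof}
By symmetry we treat $M=M^+_{0,t}$, and take the larger of the two resulting variables at the end. Write $\Psi=\Psi_{0,t}$. Let $S\subset[-2,2)^2$ be dyadic, with side $r$. By \eqref{trace},
\[
M(S)f_S^2\leq2\int_Sf^2dM+CA_S(M)\int_S|\nabla f|^2 .
\]
Combining this with the usual Poincar\'e inequality and $A_S(M)\geq M(S)$, we get
\begin{equation}\label{P1}
\int_Sf^2\leq Cr^2\,\frac{A_S(M)}{M(S)}\int_S|\nabla f|^2+\frac{4r^2}{M(S)}\int_Sf^2\,dM .
\end{equation}

Let $\Psi_S$ be the mean of $\Psi$ over $S$. Both $\operatorname{Var}\Psi_S$ and $\operatorname{Cov}(\Psi(x),\Psi_S)$, for $x\in S$, equal $\frac1{2\pi}\log\frac1r+O(1)$. On $S$ we have
\[
M=\lambda t^{\kappa/2}\exp\Big(\beta\Psi_S+\tfrac{\beta^2}2\operatorname{Var}\Psi_S-\beta^2\operatorname{Cov}(\Psi(x),\Psi_S)\Big)\,\wick{e^{\beta(\Psi-\Psi_S)}} .
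\]
So $M$ is comparable on $S$, with deterministic constants, to $r^\kappa e^{\beta\Psi_S}\wick{e^{\beta(\Psi-\Psi_S)}}$. After rescaling $S$ to the unit square, the field $\Psi-\Psi_S$ satisfies the hypothesis of (G2), uniformly in $S$ and $t$.

Fix $q\in(1,p)$. The factor $e^{\beta\Psi_S}$ cancels in the ratio $A_S(M)/M(S)$. So \eqref{frost}, the negative moments in (G2) and H\"older's inequality give
\[
\E\Big[\Big(\frac{A_S(M)}{M(S)}\Big)^q\Big]\leq C,\qquad
\E\Big[\frac1{M(S)}\Big]\leq Cr^{-2-\kappa}\,\E\big[e^{-2\beta\Psi_S}\big]^{1/2}\leq Cr^{-8}.
\]
Choose $a\in(0,1)$ with $(2-a)q>2$. With $C$ large, set
\[
Z_t:=2+C\sup_S\ell_S^{2-a}\frac{A_S(M)}{M(S)}+C\sup_S\frac{\ell_S^{11}}{M(S)} .
\]
There are $16r^{-2}$ squares of side $r$. Bound the $q$-th power of the first supremum, and the second supremum, by the corresponding sums over $S$. This gives $\E Z_t\leq C$. Moreover \eqref{P1} becomes
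\[
\int_Sf^2\leq Z_tr^a\int_S|\nabla f|^2+Z_tr^{-9}\int_Sf^2\,dM .
\]
Let $r$ be the largest dyadic length with $r\leq(\delta/Z_t)^{1/a}$. Then $r\leq\delta$, so $\Lambda$ is tiled by dyadic squares of side $r$. Summing over them gives the result with $K=10+9/a$.
\end{proof}

\end{document}
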